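\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Av}{Av}

\title{Any finite coloring of the plane contains monochromatic pairs at all large distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Bukh predicts that, for any algebraically independent set of distances, the plane has a finite coloring with no monochromatic pair at any of these distances. We disprove it by showing that every finite coloring of the plane, measurable or not, has a color class that realizes all sufficiently large and all sufficiently small distances. This determines exactly which sets of distances can be avoided with finitely many colors. We also show that, for every set of forbidden distances and in every dimension at least two, requiring the color classes to be measurable does not change the number of colors needed.
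\end{abstract}

\maketitle

\section{Introduction}

We write $\E^n$ for $\R^n$ with its usual metric. Given a nonempty set $D\subset(0,\infty)$, we say that a set \emph{avoids} $D$ if no two of its points are at a distance belonging to $D$, and that a coloring avoids $D$ if every color class does. The least number of colors in such a coloring of $\E^n$ is denoted $\chi_D(\E^n)$; it is $\infty$ if no finite number suffices. No regularity is required of the color classes, and we work in ZFC. The first question to ask about $\chi_D(\E^n)$ is for which $D$ it is finite. Our main result answers this.

\begin{thm}\label{thm:main}
In any finite coloring of $\E^2$, some color class contains two points at distance $d$ for every sufficiently large $d$ and for every sufficiently small $d>0$.
\end{thm}

The case $D=\{1\}$ is the Hadwiger--Nelson problem. Seven colors suffice there, de Grey \cite{dG18} showed that five are needed, and a recent preprint of OpenAI \cite{OAI} raises this to six. For infinite $D$, much more has been known about measurable colorings than about general ones. A measurable planar set of positive upper density realizes all large distances, by work of Furstenberg, Katznelson, and Weiss \cite{FKW}, Falconer and Marstrand \cite{FM86}, and Bourgain \cite{B86}. It realizes all small distances by a theorem of Steinhaus \cite{S20}.

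Without measurability, the arithmetic of $D$ can matter. On the line, for instance, two colors avoid any $D$ that is linearly independent over $\Q$. Bukh \cite{Bukh} conjectured that the plane behaves similarly, in that $\chi_D(\E^2)$ is finite whenever $D$ is algebraically independent. The results in the opposite direction that we know of all concern distances with algebraic ratios. In the list below, $\chi^{\mathrm m}_D$ is the version of $\chi_D$ in which the color classes must be Lebesgue measurable.

\begin{itemize}
\item $\chi_D(\E^2)=\infty$ if $D$ is the set of odd integers (Davies \cite{Dodd}).
\item The same holds for the primes and for polynomial sequences of integers (Davies, McCarty, and Pilipczuk \cite{DMP}).
\item Every finite coloring of $\E^4$ has monochromatic pairs at all large distances $d$ with $d^2\in\Q$ (Davies \cite{D26}).
\item $\chi_D(\E^n)=\chi_D^{\mathrm m}(\E^n)$ if $n\ge4$ and $D$ is a finite set of square roots of rationals (Davies \cite{D26}).
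\item In the plane, a coloring avoiding $\{1\}$ yields a measurable one that does so almost everywhere. This rests on a rigidity theorem for characters of the field of algebraic numbers (OpenAI \cite[Theorem 2.3]{OAI}).
\item That rigidity theorem implies $\chi_{\{1\}}(\E^3)=\chi^{\mathrm m}_{\{1\}}(\E^3)$ (Koshelev, Kupavskii, and Voronov \cite{KKV}). It also describes the radial positive definite functions on the algebraic points of the plane (Hoff, Hu, and Liu \cite{HHL}).
\end{itemize}

The part of Theorem~\ref{thm:main} that concerns algebraic $d$ can be deduced from the rigidity theorem of \cite{OAI}, by the short argument that ends Section~\ref{sec:proof}. That statement does not reach Bukh's conjecture, since a dilate of the algebraic numbers contains at most one element of an algebraically independent set. Theorem~\ref{thm:main} has no such restriction, and it gives the following.

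\begin{cor}\label{cor:finite}
Let $n\ge2$. Then $\chi_D(\E^n)$ is finite if and only if $\inf D>0$ and $\sup D<\infty$. In particular, Bukh's conjecture is false.
\end{cor}
\begin{proof}
If $\chi_D(\E^n)$ is finite, restrict a coloring to a plane and apply Theorem~\ref{thm:main}. Conversely, tile $\E^n$ by cubes of diameter less than $\inf D$, and color them periodically so that distinct cubes of the same color are more than $\sup D$ apart. Finally, the unbounded set $\{e^{\sqrt p}:p\text{ prime}\}$ is algebraically independent by the Lindemann--Weierstrass theorem.
\end{proof}

Davies \cite{D26} remarked that, in view of Bukh's conjecture, some algebraic condition on $D$ might be necessary for the equality $\chi_D=\chi_D^{\mathrm m}$. We show in Appendix~\ref{app:measurable} that none is.

\begin{thm}\label{thm:measurable}
For every $n\ge2$ and every nonempty $D\subset(0,\infty)$, we have $\chi_D(\E^n)=\chi_D^{\mathrm m}(\E^n)$.
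\end{thm}

Consequently, a finite set of independent distances can already require exponentially many colors. For comparison, $7^k$ colors avoid any $k$ distances in the plane.

\begin{cor}
For every $k\geq1$ there is an $R$ such that $\chi_{\{d_1,\dots,d_k\}}(\E^2)>4^k$ whenever $d_{j+1}/d_j\ge R$ for all $j<k$.
\end{cor}
\begin{proof}
Let $m_D$ be the supremum of the upper densities of measurable planar sets avoiding $D$. Theorem~\ref{thm:measurable} gives $\chi_D(\E^2)\ge1/m_D$. Bukh \cite{Bukh} proved that $m_{\{d_1,\dots,d_k\}}\to m_{\{1\}}^k$ as all the ratios $d_{j+1}/d_j$ tend to infinity, and $m_{\{1\}}<1/4$ by \cite{ACMVZ}.
\end{proof}

We deduce Theorem~\ref{thm:main} from the next statement, in which $J_0$ is the Bessel function of order zero. It is due to Schoenberg \cite{Sch38} for continuous functions and to Crum \cite{Crum} for measurable ones. Here no regularity is assumed.

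\begin{thm}\label{thm:radial}
Let $\varphi:\R^2\to\R$ be positive definite, and suppose that $\varphi(x)$ depends only on $|x|$. Then there is a positive measure $\mu$ on $[0,\infty)$, of mass at most $\varphi(0)$, such that
\[
\varphi(x)=\int J_0(t|x|)\,d\mu(t)\qquad\text{for all }x\neq0.
\]
\end{thm}

The link with colorings is standard. The group of orientation-preserving isometries of $\E^2$ is solvable, so there is a right-invariant mean $M$ on all bounded functions on this group. For an arbitrary set $A\subset\E^2$, put
\[
\delta_A=M_g\big[\one_A(g0)\big],\qquad \varphi_A(x)=M_g\big[\one_A(g0)\one_A(gx)\big].
\]
By invariance, $\varphi_A$ is radial and $M_g[\one_A(gy)\one_A(gz)]=\varphi_A(z-y)$. Moreover,
\[
\sum_{j,k}c_j\overline{c_k}\big(\varphi_A(x_j-x_k)-\delta_A^2\big)=M_g\Big[\,\Big|\sum_jc_j\big(\one_A(gx_j)-\delta_A\big)\Big|^2\,\Big]\geq0,
\]
so $\varphi_A-\delta_A^2$ and $\varphi_A$ are positive definite. If $\varphi_A(x)>0$, then $A$ realizes the distance $|x|$.

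We record one more application. Conlon and Fox \cite{CF19} showed that a red unit pair and a blue copy of $K$ can be avoided simultaneously if $K$ is $1$-separated and has enough points in terms of its diameter. The following shows that having many points is not enough by itself.

\begin{cor}
There is a constant $c>0$ such that every red-blue coloring of $\E^2$ contains either two red points at distance $1$, or a blue congruent copy of every finite set $K\subset\E^2$ of diameter at most $c|K|^{-4}$.
\end{cor}
\begin{proof}
Suppose that the red set $A$ avoids $\{1\}$. Since $J_0(s)$ and $J_0'(s)$ are $O(s^{-1/2})$, we have $|J_0(tr)-J_0(t)|\le c_0|r-1|^{1/2}$ for all $t\ge0$ and $r\in[\frac12,\frac32]$, with $c_0$ absolute. Theorem~\ref{thm:radial} then gives $\varphi_A(x)\le c_0\big||x|-1\big|^{1/2}$ for $|x|$ in this range. Let $v$ be a unit vector. If $K$ has no blue copy, then $gK$ and $g(K+v)$ both meet $A$ for every $g$. Taking the mean, we get
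\[
1\le\sum_{y,z\in K}\varphi_A(v+z-y)\le c_0|K|^2(\operatorname{diam}K)^{1/2},
\]
which is false for small $c$.
\end{proof}

One geometric step of our proof resembles an argument of Currier, Moore, and Yip \cite{CMY} on monochromatic three-term progressions. They first pin down a coloring on a grid. They then spin the grid about a point, so that one forced distance fills out a circle, and get a contradiction because two nearby circles intersect. Lemma~\ref{lem:circles} is a quantitative two-circle argument for characters of a countable field.

The idea of studying rotation-invariant measures on discontinuous characters belongs to \cite{OAI}, and Proposition~\ref{prop:wild} below is their theorem when the field consists of the algebraic numbers. To our knowledge their proof, like ours, uses the structure theory of Furstenberg \cite{F77} and Zimmer \cite{Z76}. We claim no priority for that strategy, nor that their method is confined to algebraic numbers. The proof given here is complete and does not use their theorem. It is built on the identity \eqref{eq:flip}, an instance of the root-flipping device familiar from phase retrieval.

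\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Identify $\E^2$ with $\C$, and fix a countable real closed subfield $F\subset\R$. Every countable set of reals lies in such a field. Put
\[
L=F(i),\qquad U=\{u\in L:|u|=1\}.
\]
The field $L$ is algebraically closed, so $u\mapsto u^k$ maps $U$ onto $U$ for every integer $k\ne0$. Two elements of $L$ with the same modulus differ by a factor in $U$.

Let $X$ be the compact metrizable group of all characters of the discrete additive group $L$, and write $e_x(\xi)=\xi(x)$ for $x\in L$ and $\xi\in X$. We write the group law of $X$ additively. Then $X$ is a vector space over $L$, with $(a\xi)(x)=\xi(ax)$. The characters $x\mapsto e^{i\,w\cdot x}$, with $w\in\R^2$, form a $\sigma$-compact subspace $C$.

For a finite measure $\nu$ on $X$, put $\widehat\nu(x)=\int e_x\,d\nu$. We will use the following fact:
\begin{equation}\label{eq:bochner}
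\nu\text{ is carried by }C\iff\widehat\nu\text{ is continuous at }0\text{ in the Euclidean topology}.
\end{equation}
The forward direction is dominated convergence. For the converse, $\widehat\nu$ is uniformly continuous, so it extends to a continuous positive definite function on $\R^2$. Bochner's theorem and the uniqueness of Fourier transforms then apply.

A Borel probability measure $\sigma$ on $X$ is \emph{invariant} if it is preserved by $U$. In that case $\widehat\sigma$ is real and radial. Following \cite{OAI}, we call $\sigma$ \emph{wild} if it is invariant and $\sigma(C)=0$. Almost all ergodic components of a wild measure are wild. Nearly all of our work goes into the following statement.

\begin{prop}\label{prop:wild}
If $\sigma$ is wild, then $\widehat\sigma(x)=0$ for all $x\ne0$.
\end{prop}

The argument has two parts. The first uses intersecting circles to bound $\widehat\sigma$ away from $1$, and shows that wildness survives weak limits. The second expresses $\widehat\sigma(a)\widehat\sigma(b)$ as the mean of a long product, each factor of which obeys a bound of this kind.

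\begin{lem}\label{lem:circles}
If $\sigma$ is wild, then $|\widehat\sigma(x)|\le 2^{-1/2}$ for all $x\ne0$.
\end{lem}
\begin{proof}
Let $r=|x|$, and let $y\in L$ satisfy $0<|y|\le2r$. The circles of radius $r$ about $0$ and $y$ meet at a point $z$, which lies in $L$ because $F$ is real closed. By the Cauchy--Schwarz inequality,
\[
4\widehat\sigma(r)^2=\Big|\int(e_z+e_{z-y})\,d\sigma\Big|^2\le\int|e_z+e_{z-y}|^2\,d\sigma=2+2\widehat\sigma(y).
\]
Thus $\widehat\sigma(y)\ge2\widehat\sigma(r)^2-1$ whenever $|y|\le2r$.

To finish, we use a minimal-norm argument in the style of de Leeuw and Glicksberg \cite{dLG}. Let $W_\eps$ be the closed convex hull in $L^2(\sigma)$ of $\{e_y:|y|<\eps\}$, and let $v_\eps$ be its element of least norm. Then
\begin{equation}\label{eq:convex}
\|w-v_\eps\|^2\le\|w\|^2-\|v_\eps\|^2\qquad(w\in W_\eps).
\end{equation}
As $\eps$ decreases to $0$, the sets $W_\eps$ shrink and the norms $\|v_\eps\|\le1$ increase. So \eqref{eq:convex} shows that $v_\eps$ converges to some $v\in\bigcap_\eps W_\eps$.

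If $|y|<\eps/2$, then $v$ and $e_yv$ both lie in $W_\eps$, and they have the same norm. Hence $\|e_yv-v\|^2\le4(\|v\|^2-\|v_\eps\|^2)$, and so $e_yv\to v$ as $y\to0$. By \eqref{eq:bochner}, the measure $|v|^2\sigma$ is carried by $C$. Since $\sigma(C)=0$, we have $v=0$. But $v\in W_{r}$, so $0=\int v\,d\sigma\ge2\widehat\sigma(r)^2-1$.
\end{proof}

We now introduce the identity that drives the proof. Let $m\ge3$ be odd, and define
\[
q_0(\rho)=\rho^{m-1},\qquad q_j(\rho)=(1-\rho^2)\rho^{m-1-j}\quad(1\le j\le m-1),\qquad q_m(\rho)=-\rho.
\]
These are the coefficients of $(1-\rho u)\sum_{j=0}^{m-1}\rho^{m-1-j}u^j$ as a polynomial in $u$. For real $\rho$ and $|u|=1$ we have $|1-\rho u|=|u-\rho|$, and therefore
\begin{equation}\label{eq:flip}
\Big|\sum_{j=0}^mq_j(\rho)u^j\Big|=|u^m-\rho^m|.
\end{equation}
The polynomials $q_0,\dots,q_m$ have degree at most $m$ and are linearly independent. Indeed, $q_1,\dots,q_{m-1}$ have distinct degrees and vanish at $\pm1$, while the values of $q_0$ and $q_m$ at $(1,-1)$ are $(1,1)$ and $(-1,1)$.

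By an \emph{$m$-coupling} of $\sigma$ we mean a probability measure $\lambda$ on tuples $(\xi_0,\dots,\xi_m)\in X^{m+1}$ such that
\begin{itemize}
\item[(a)] for all $j\ne k$, the pair $(\xi_j,\xi_k)$ has law $\sigma\times\sigma$, and
\item[(b)] for all $\rho\in F$, the characters $\sum_jq_j(\rho)\xi_j$ and $\xi_m-\rho^m\xi_0$ have the same law.
\end{itemize}
Fix a F\o lner sequence $(\Phi_N)$ in the countable abelian group $U$, and write $\Av$ for the average over a finite set.

\begin{lem}\label{lem:coupling}
Every ergodic invariant measure $\sigma$ has an $m$-coupling $\lambda$. It can be chosen so that, along a subsequence of $N$,
\begin{equation}\label{eq:lambda}
\int\prod_{j=0}^mf_j(\xi_j)\,d\lambda=\lim_N\Av_{u\in\Phi_N}\int\prod_{j=0}^mf_j(u^j\xi)\,d\sigma(\xi)
\end{equation}
for all bounded Borel functions $f_0,\dots,f_m$.
\end{lem}
\begin{proof}
Let $\lambda_N$ be the law of $(\xi,u\xi,\dots,u^m\xi)$, where $\xi$ has law $\sigma$ and $u$ is independent and uniform in $\Phi_N$. Let $\lambda$ be a subsequential weak limit. Then \eqref{eq:lambda} holds for continuous functions. All marginals are $\sigma$, so it extends to bounded Borel functions by approximation in $L^1(\sigma)$.

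For $j\neq k$, the action $\xi\mapsto u^{k-j}\xi$ of $U$ is ergodic, because $u\mapsto u^{k-j}$ is onto. The mean ergodic theorem therefore gives (a). For each fixed $u$, the scalars $\sum_jq_j(\rho)u^j$ and $u^m-\rho^m$ differ by a factor in $U$, by \eqref{eq:flip}. Multiplying $\xi$ by either of them thus gives the same law. So (b) holds for each $\lambda_N$, and hence for $\lambda$.
\end{proof}

Property (a) will be used through an elementary bound. Suppose that $Y_0,\dots,Y_m$ are pairwise independent, take values in $[0,1]$, and have means at most $\theta<1$. By Chebyshev's inequality, their average exceeds $(1+\theta)/2$ with probability at most $(1-\theta)^{-2}(m+1)^{-1}$. The inequality of arithmetic and geometric means then gives
\begin{equation}\label{eq:cheb}
\int\prod_{j=0}^mY_j\le\Big(\frac{1+\theta}2\Big)^{m+1}+\frac1{(1-\theta)^2(m+1)},
\end{equation}
and the right side tends to $0$ as $m\to\infty$.

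\begin{lem}\label{lem:closed}
A weak limit of wild measures is wild.
\end{lem}
\begin{proof}
Let $\W$ be the set of invariant measures $\sigma$ that satisfy $|\widehat\sigma(x)|\le2^{-1/2}$ for all $x\ne0$ and have an $m$-coupling for every odd $m\geq 3$. Properties (a) and (b) pass to weak limits, so $\W$ is compact. By Lemmas~\ref{lem:circles} and~\ref{lem:coupling}, it contains every wild ergodic measure.

We claim that every $\sigma\in\W$ is wild. Put $p=\sigma(C)$. The bound on $\widehat\sigma$ and \eqref{eq:bochner} show that $p<1$. Let $\lambda$ be an $m$-coupling, and for $\rho\in F$ let $A_\rho$ be the event that $\sum_jq_j(\rho)\xi_j\in C$. By (a) and (b),
\[
\lambda(A_\rho)=\lambda(\xi_m-\rho^m\xi_0\in C)\ge\lambda(\xi_0\in C,\ \xi_m\in C)=p^2.
\]
Suppose that some $\xi_j$ is not in $C$. Since the $q_j$ are linearly independent, $\sum_jq_j(\rho)\xi_j+C$ is then a nonzero polynomial in $\rho$, of degree at most $m$, with coefficients in the vector space $X/C$. So at most $m$ of the events $A_\rho$ occur. Averaging over $s$ distinct values of $\rho$ gives $p^2\le\lambda(C^{m+1})+m/s$, and hence $p^2\le\lambda(C^{m+1})$. By \eqref{eq:cheb} with $Y_j=\one_C(\xi_j)$ and $\theta=p$, the last quantity tends to $0$ as $m\to\infty$. Thus $p=0$, as claimed.

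Now let $\sigma_k\to\sigma$ with each $\sigma_k$ wild. By the ergodic decomposition, $\sigma_k=\int\tau\,d\pi_k(\tau)$ for a probability measure $\pi_k$ on $\W$. If $\pi$ is a subsequential weak limit of the $\pi_k$, then $\sigma=\int\tau\,d\pi(\tau)$. As $\pi$ is carried by $\W$, it follows that $\sigma$ is invariant and $\sigma(C)=0$.
\end{proof}

For the second part, fix a wild ergodic measure $\sigma$. A \emph{factor} is a $U$-invariant sub-$\sigma$-algebra $\Y$ of the Borel sets of $X$, taken modulo null sets. Let $P_\Y$ be the conditional expectation, and let $\sigma_\xi$ be the conditional measure at $\xi$. The sets on which $\xi\mapsto\sigma_\xi$ is constant are the \emph{fibers}. The relative product
\[
\sigma\times_\Y\sigma=\int\sigma_\xi\times\sigma_\xi\,d\sigma(\xi)
\]
is invariant under the diagonal action of $U$. Let $\sigma^\Y$ be the law of $\xi-\xi'$ under this measure. It is invariant, and
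\begin{equation}\label{eq:diff}
\widehat{\sigma^\Y}(x)=\|P_\Y e_x\|_2^2 .
\end{equation}

\begin{lem}\label{lem:factor}
There is a factor $\Y$ such that $\sigma^\Y$ is wild and $\sigma\times_\Y\sigma$ is ergodic.
\end{lem}
\begin{proof}
Call $\Y$ \emph{admissible} if $\sigma^\Y$ is wild. For $\xi\notin C$, the cosets $u\xi+C$ with $u\in U$ are distinct and have equal measure, so they are null. By Fubini's theorem, the trivial factor is admissible. The join of a chain of admissible factors is admissible, by \eqref{eq:diff}, martingale convergence, and Lemma~\ref{lem:closed}. So Zorn's lemma provides a maximal admissible factor $\Y$.

Let $H$ be a bounded real invariant function on $(X^2,\sigma\times_\Y\sigma)$. We must show that it is constant, and we use the usual construction of an isometric extension. For $\xi,\xi'$ in the same fiber, put
\[
d(\xi,\xi')=\|H(\xi,\cdot)-H(\xi',\cdot)\|_{L^2(\sigma_\xi)}.
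\]
This function is invariant, and it is a separable pseudometric on each fiber. For $\eps>0$, the quantity $\sigma_\xi\{\xi':d(\xi,\xi')<\eps\}$ is an invariant function of $\xi$, so it is almost everywhere a constant $b_\eps$. Separability gives $b_\eps>0$. Therefore
\[
S_\eps f(\xi)=\frac1{b_\eps}\int_{d(\xi,\xi')<\eps}f(\xi')\,d\sigma_\xi(\xi')
\]
defines a self-adjoint contraction of $L^2(\sigma)$.

Let $\Y'$ be the factor generated by $\Y$ and the functions
\[
h_f(\xi)=\int H(\xi,\xi')f(\xi')\,d\sigma_\xi(\xi'),\qquad f\text{ real and continuous on }X.
\]
The fiber of $\xi$ and the values $h_f(\xi)$, for a countable dense set of $f$, determine $H(\xi,\cdot)$ as an element of $L^2(\sigma_\xi)$. Hence $S_\eps$ has range in $L^2(\Y')$ and, being self-adjoint, vanishes on its orthogonal complement. The bounded $\Y$-measurable functions and the $h_f$ generate a dense subalgebra of $L^2(\Y')$. Each member $h$ of this algebra is uniformly Lipschitz with respect to $d$ along the fibers, so $S_\eps h\to h$ as $\eps\to0$. It follows that $S_\eps\to P_{\Y'}$ strongly.

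Condition $\sigma\times_\Y\sigma$ on the invariant event $\{d<\eps\}$, and let $\tau_\eps$ be the resulting law of $\xi-\xi'$. It is invariant and absolutely continuous with respect to $\sigma^\Y$, so it is wild. Also,
\[
\widehat{\tau_\eps}(x)=\langle e_x,S_\eps e_x\rangle\longrightarrow\|P_{\Y'}e_x\|_2^2\qquad(\eps\to0).
\]
By \eqref{eq:diff} and Lemma~\ref{lem:closed}, $\Y'$ is admissible, so $\Y'=\Y$. Each $h_f$ is then almost everywhere constant on fibers, and $d=0$ almost everywhere. This means that $H(\xi,\xi')$ is a function of $\xi'$ alone. It is invariant and $\sigma$ is ergodic, so it is constant.
\end{proof}

The next lemma is Furstenberg's theorem on weakly mixing extensions \cite{F77}, adapted to the group $U$. Its short proof is in Appendix~\ref{app:mixing}.

\begin{lem}\label{lem:mixing}
Suppose that $\sigma\times_\Y\sigma$ is ergodic. For distinct integers $k_0,\dots,k_m$ and bounded Borel functions $f_0,\dots,f_m$, we have
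\[
\lim_{N\to\infty}\Av_{u\in\Phi_N}\int\Big(\prod_{j=0}^mf_j(u^{k_j}\xi)-\prod_{j=0}^m(P_\Y f_j)(u^{k_j}\xi)\Big)\,d\sigma(\xi)=0.
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:wild}]
By the ergodic decomposition, we may assume that $\sigma$ is ergodic. Take $\Y$ from Lemma~\ref{lem:factor}. Let $a>b>0$ be elements of $F$, let $m\geq3$ be odd, and let $\lambda$ be the $m$-coupling from Lemma~\ref{lem:coupling}. Put $\rho=(b/a)^{1/m}\in F$. Since $0<\rho<1$, all the numbers $x_j=aq_j(\rho)$ are nonzero. Using (a), then (b), and then Lemma~\ref{lem:mixing} with \eqref{eq:lambda}, we obtain
\[
\widehat\sigma(a)\widehat\sigma(b)=\int e_a(\xi_m-\rho^m\xi_0)\,d\lambda=\int\prod_{j=0}^me_{x_j}(\xi_j)\,d\lambda=\int\prod_{j=0}^m(P_\Y e_{x_j})(\xi_j)\,d\lambda.
\]
The variables $Y_j=|P_\Y e_{x_j}|(\xi_j)$ are pairwise independent and lie in $[0,1]$. By \eqref{eq:diff} and Lemma~\ref{lem:circles}, applied to the wild measure $\sigma^\Y$, their means are at most $2^{-1/4}$. Letting $m\to\infty$ in \eqref{eq:cheb} shows that $\widehat\sigma(a)\widehat\sigma(b)=0$.

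So there is at most one $r>0$ with $\widehat\sigma(r)\ne0$. If there were one, the mean ergodic theorem would give
\[
\widehat\sigma(r)^2=\lim_N\Av_{u\in\Phi_N}\widehat\sigma(r+ur).
\]
The summand vanishes unless $|1+u|\in\{0,1\}$, which holds for only three values of $u$. The limit is therefore $0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
By Bochner's theorem for the discrete group $L$, the restriction of $\varphi$ to $L$ is $\widehat\nu$ for a unique positive measure $\nu$ on $X$, of mass $\varphi(0)$. Uniqueness shows that $\nu$ is preserved by $U$. By Proposition~\ref{prop:wild}, the part of $\nu$ outside $C$ contributes nothing to $\varphi(x)$ for $x\ne0$.

The part on $C$ comes from a measure $\nu'$ on $\R^2$. For $x\in L\setminus\{0\}$, the Fourier transform of $\nu'$ is continuous and equals $\varphi(x)$ on the dense subset $Ux$ of a circle. Averaging over that circle gives
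\[
\varphi(x)=\int J_0(t|x|)\,d\mu_F(t)\qquad(x\in L\setminus\{0\}),
\]
where $\mu_F$ is the image of $\nu'$ under $w\mapsto|w|$.

The right side is a continuous function of $|x|$. It does not depend on $F$, because its values at the positive rationals do not. Every point of the plane lies in $F(i)$ for some choice of $F$, so any one of the measures $\mu_F$ works for all $x\neq 0$.
\end{proof}

We can now prove Theorem~\ref{thm:main}. In a coloring with $k$ colors, the numbers $\delta_A$ of the color classes sum to $1$, so some class $A$ has $\delta_A\ge1/k$. Applying Theorem~\ref{thm:radial} to $\varphi_A-\delta_A^2$, we find a finite positive measure $\mu$ with
\[
\varphi_A(x)=\delta_A^2+\int J_0(t|x|)\,d\mu(t)\qquad(x\ne0).
\]
By dominated convergence, the integral tends to $\mu(\{0\})\ge0$ as $|x|\to\infty$, and to $\mu([0,\infty))\ge0$ as $|x|\to0$. Hence $\varphi_A(x)>0$ whenever $|x|$ is sufficiently large or sufficiently small, and $A$ realizes all these distances.\qed

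\begin{thebibliography}{99}

\bibitem{ACMVZ}
G.~Ambrus, A.~Csisz\'arik, M.~Matolcsi, D.~Varga, and P.~Zs\'amboki.
\newblock The density of planar sets avoiding unit distances.
\newblock {\em Math. Program.}, 207:303--327, 2024.

\bibitem{B86}
J.~Bourgain.
\newblock A {S}zemer\'edi type theorem for sets of positive density in $\mathbf R^k$.
\newblock {\em Israel J. Math.}, 54:307--316, 1986.

\bibitem{Bukh}
B.~Bukh.
\newblock Measurable sets with excluded distances.
\newblock {\em Geom. Funct. Anal.}, 18:668--697, 2008.

\bibitem{CF19}
D.~Conlon and J.~Fox.
\newblock Lines in {E}uclidean {R}amsey theory.
\newblock {\em Discrete Comput. Geom.}, 61:218--225, 2019.

\bibitem{Crum}
M.~M. Crum.
\newblock On positive-definite functions.
\newblock {\em Proc. London Math. Soc. (3)}, 6:548--560, 1956.

\bibitem{CMY}
G.~Currier, K.~Moore, and C.~H. Yip.
\newblock Any two-coloring of the plane contains monochromatic 3-term arithmetic progressions.
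\newblock {\em Combinatorica}, 44:1367--1380, 2024.

\bibitem{Dodd}
J.~Davies.
\newblock Odd distances in colourings of the plane.
\newblock {\em Geom. Funct. Anal.}, 34:19--31, 2024.

\bibitem{D26}
J.~Davies.
\newblock Measurable obstructions for unmeasurable colourings, 2026.
\newblock arXiv:2610.12301.

\bibitem{DMP}
J.~Davies, R.~McCarty, and M.~Pilipczuk.
\newblock Prime and polynomial distances in colourings of the plane.
\newblock Preprint, 2023.

\bibitem{dG18}
A.~D. N.~J. de~Grey.
\newblock The chromatic number of the plane is at least 5.
\newblock {\em Geombinatorics}, 28:18--31, 2018.

\bibitem{dLG}
K.~de~Leeuw and I.~Glicksberg.
\newblock The decomposition of certain group representations.
\newblock {\em J. Analyse Math.}, 15:135--192, 1965.

\bibitem{FM86}
K.~J. Falconer and J.~M. Marstrand.
\newblock Plane sets with positive density at infinity contain all large distances.
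\newblock {\em Bull. London Math. Soc.}, 18:471--474, 1986.

\bibitem{F77}
H.~Furstenberg.
\newblock Ergodic behavior of diagonal measures and a theorem of {S}zemer\'edi on arithmetic progressions.
\newblock {\em J. Analyse Math.}, 31:204--256, 1977.

\bibitem{FKW}
H.~Furstenberg, Y.~Katznelson, and B.~Weiss.
\newblock Ergodic theory and configurations in sets of positive density.
\newblock In {\em Mathematics of {R}amsey theory}, pages 184--198. Springer, Berlin, 1990.

\bibitem{HHL}
R.~Hoff, G.~Hu, and Y.~Liu.
\newblock Euclidean {R}amsey theory for lines and finite configurations, 2026.
\newblock arXiv:2611.14131.

\bibitem{KKV}
M.~Koshelev, A.~Kupavskii, and V.~Voronov.
\newblock Ordinary and measurable colorings of {E}uclidean three-space, 2026.
\newblock arXiv:2610.18907.

\bibitem{OAI}
OpenAI.
\newblock The {E}uclidean plane is not five-colorable, 2026.
\newblock Preprint, \url{github.com/openai/math}.

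\bibitem{Sch38}
I.~J. Schoenberg.
\newblock Metric spaces and completely monotone functions.
\newblock {\em Ann. of Math. (2)}, 39:811--841, 1938.

\bibitem{S20}
H.~Steinhaus.
\newblock Sur les distances des points dans les ensembles de mesure positive.
\newblock {\em Fund. Math.}, 1:93--104, 1920.

\bibitem{Z76}
R.~J. Zimmer.
\newblock Ergodic actions with generalized discrete spectrum.
\newblock {\em Illinois J. Math.}, 20:555--588, 1976.

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:mixing}}\label{app:mixing}

Write $R_uf(\xi)=f(u\xi)$. We use induction on $m$, the case $m=0$ being trivial. Let $m\ge1$. By telescoping, it suffices to show that
\[
\Av_{u\in\Phi_N}\int\prod_{j=0}^mR_{u^{k_j}}f_j\,d\sigma\longrightarrow0
\]
when all $|f_j|\le1$ and one of the functions has conditional expectation zero. Relabeling, and using the invariance of $\sigma$, we may assume that $P_\Y f_1=0$ and $k_0=0$. Then $k_1\ne0$. It is enough to prove that the average of $a_u=\prod_{j=1}^mR_{u^{k_j}}f_j$ tends to $0$ in $L^2(\sigma)$.

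For every $s$, van der Corput's inequality gives
\[
\limsup_N\Big\|\Av_{u\in\Phi_N}a_u\Big\|_2^2\le\Av_{h,h'\in\Phi_s}\gamma(h/h'),\qquad\text{where}\quad\gamma(h)=\limsup_N\Big|\Av_{u\in\Phi_N}\langle a_{uh},a_u\rangle\Big|.
\]
Now $\langle a_{uh},a_u\rangle=\int\prod_{j=1}^mR_{u^{k_j}}\big(R_{h^{k_j}}f_j\cdot\overline{f_j}\big)\,d\sigma$ involves only $m$ functions. By induction, each of them may be replaced by its conditional expectation in the limit. Hence
\[
\gamma(h)^2\le\big\|P_\Y\big(R_{h^{k_1}}f_1\cdot\overline{f_1}\big)\big\|_2^2=\langle R_{h^{k_1}}G,G\rangle,
\]
where $G(\xi,\xi')=f_1(\xi)\overline{f_1(\xi')}$ and the last inner product is taken in $L^2(\sigma\times_\Y\sigma)$. Therefore
\[
\Av_{h,h'\in\Phi_s}\gamma(h/h')^2\le\Big\|\Av_{h\in\Phi_s}R_{h^{k_1}}G\Big\|_2^2 .
\]
The function $G$ has integral $\|P_\Y f_1\|_2^2=0$, the measure $\sigma\times_\Y\sigma$ is ergodic, and $h\mapsto h^{k_1}$ maps $U$ onto $U$. By the mean ergodic theorem, the right side tends to $0$ as $s\to\infty$.\qed

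\section{Proof of Theorem \ref{thm:measurable}}\label{app:measurable}

Given Proposition~\ref{prop:wild}, the proof follows a known pattern. Projecting a random coloring onto its continuous part is the method of \cite{OAI}. Rotations in coordinate planes are used in \cite{KKV,HHL}, and the completion step at the end is taken from \cite{D26,KKV}.

Suppose that a $k$-coloring of $\E^n$ avoids $D$. Choose $F$ so that $D\cap F$ is dense in $D$. For $0\le j\le n-1$, put
\[
V_j=\{v\in F^n:|v|\in D\text{ and }v_1,\dots,v_j\ne0\}.
\]
Let $\Delta\subset\R^k$ be the simplex of probability vectors. A \emph{field} is a random map $p:F^n\to\Delta$ whose law is translation invariant. These laws form a weakly compact convex set. Call a field \emph{$j$-good} if
\begin{itemize}
\item[(i)] $p_c(0)p_c(v)=0$ almost surely, for every color $c$ and every $v\in V_j$, and
\item[(ii)] when $j\geq1$, the field is mean-square continuous along each of the first $j+1$ coordinate axes.
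\end{itemize}
Regard the given coloring as a map to the vertices of $\Delta$. Averaging its translates along a F\o lner sequence of $F^n$, and taking a weak limit, gives a $0$-good field.

\medskip
\noindent\textbf{Step 1: from a $(j-1)$-good field to a $j$-good field, for $1\le j\le n-1$.}
Identify the plane of the coordinates $j$ and $j+1$ with $L$, and let $U$ act on $F^n$ by rotating this plane. Average the law over $\Phi_N$ and take a weak limit. The new law is invariant under translations and under $U$. It still satisfies (i) on $V_{j-1}$, because this set is $U$-invariant. It also has the same mean-square increments as before along the first $j-1$ axes, which $U$ fixes.

Let $T_x$ denote translation by $x$ on the $L^2$ space of this law. Let $\mathcal H$ be the closed subspace of those $f$ for which $T_zf\to f$ as $z\to0$ in $L$, and let $P$ be the orthogonal projection onto it. The space $\mathcal H$ contains the constants, and it is closed under taking real parts and positive parts. So $P$ fixes constants and preserves nonnegativity. It also commutes with translations and with $U$, since these preserve $\mathcal H$.

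Fix a color $c$, and put $f=p_c(0)$ and $w=f-Pf$. Both functions are $U$-invariant. By \eqref{eq:bochner}, $\mathcal H$ is the spectral subspace of $C$ for the translations by $L$. Hence the spectral measure of $w$ is zero or a multiple of a wild measure. By Proposition~\ref{prop:wild}, the vectors $T_zw$ with $z\in L$ are pairwise orthogonal.

Let $v\in V_j$. Its rotations $uv$ are distinct and differ by elements of $L$, so the vectors $T_{uv}w$ with $u\in U$ are pairwise orthogonal. They all have the same norm and the same inner product with $w$. By Bessel's inequality, this inner product is zero. Therefore
\[
\langle Pf,T_vPf\rangle=\langle f,T_vf\rangle-\langle w,T_vw\rangle=0 .
\]
Thus the field $p'_c(x)=T_xP\big(p_c(0)\big)$, which takes values in $\Delta$, satisfies (i) on $V_j$. It is continuous along the axes $j$ and $j+1$ by construction. It is continuous along the earlier axes because $P$ is a contraction commuting with translations. So it is $j$-good.

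\medskip
\noindent\textbf{Step 2: a measurable coloring of almost all points.}
An $(n-1)$-good field is uniformly mean-square continuous. It therefore extends to a mean-square continuous field on $\R^n$, which has a jointly measurable version. By continuity, $p_c(x)p_c(x+v)=0$ almost surely for each $x\in\R^n$ and $v\in V_{n-1}$. As $V_{n-1}$ is countable, Fubini's theorem gives a sample for which all these equations hold for almost every $x$.

Let $B_c$ be the set of $x$ for which $c$ is the first color with $p_c(x)>0$ in this sample. Then $B_c\cap(B_c-v)$ is null for every $v\in V_{n-1}$. The set $V_{n-1}$ is dense in $\{v\in\R^n:|v|\in D\}$, and translation is continuous in $L^1_{\mathrm{loc}}$. So $B_c\cap(B_c-v)$ is null whenever $|v|\in D$. It follows that the set $B_c'$ of Lebesgue density points of $B_c$ avoids $D$. The sets $B_c'$ are disjoint and cover almost all of $\R^n$.

\medskip
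\noindent\textbf{Step 3: the remaining null set.}
Let $S\subset\R^n$ be finite. By the definition of density points, there is a small vector $h$ such that $S+h\subset\bigcup_cB_c'$, and $x+h\in B_c'$ whenever $x\in S\cap B_c'$. Give each $x\in S$ the color of $x+h$. This coloring of $S$ avoids $D$ and agrees with the colors already assigned.

By compactness, the coloring of $\bigcup_cB_c'$ extends to a $k$-coloring of $\E^n$ that avoids $D$. Its classes differ from the $B_c'$ by null sets, so they are Lebesgue measurable. Hence $\chi_D^{\mathrm m}(\E^n)\le\chi_D(\E^n)$, and the reverse inequality is immediate.\qed

\end{document}
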